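\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\db}{\bar\partial}
\newcommand{\om}{\omega}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Rea}{Re}

\begin{document}

\title[Hamiltonian groups of del Pezzo surfaces]{Hamiltonian groups of del Pezzo surfaces of degree three and two, and spaces of ball packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hamiltonian diffeomorphism groups of the monotone blow-ups of $\CP^2$ at six and seven points are weakly contractible. To do so we show that every symplectic fibration with one of these fibers and homologically trivial monodromy is a family of del Pezzo surfaces. As an application we find all higher homotopy groups of the spaces of packings of $\CP^2$ by six or seven balls of capacity $1/3$.
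\end{abstract}

\maketitle

\noindent{\bf MSC classes:} 53D35, 57R17, 14J26

\section{Introduction}

Pseudoholomorphic curves have determined the homotopy type of the symplectomorphism group for a short list of closed $4$-manifolds, beginning with $\CP^2$ in \cite{Gr} and the rational ruled surfaces in \cite{AM}. Let $X_n$ be the blow-up of $\CP^2$ at $n\le 8$ points with its monotone form $\om$, normalized by $[\om]=c_1$. For these manifolds the list stops at $n=5$. Evans \cite{Ev} showed that $\Ham(X_3)$ is weakly equivalent to a $2$-torus and that $\Ham(X_4)$ and $\Ham(X_5)$ are weakly contractible. The next two cases are the cubic surface and the double plane branched along a quartic. There is work on the components of their symplectomorphism groups, see \cite{Se} and \cite{LLW}, but to our knowledge the homotopy type of the identity component has remained open. We settle both cases.

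\begin{theorem}\label{thm:ham}
The groups $\Ham(X_6,\om)$ and $\Ham(X_7,\om)$, with the $C^\infty$-topology, are weakly contractible.
\end{theorem}

Thus a symplectic fibration with one of these fibers is determined by its monodromy, and is trivial if the base is simply connected.

We deduce this from a statement about families. Let $\Symp_h(X_n)$ be the group of symplectomorphisms acting trivially on homology. Let $\MM_n$ be the space of ordered $n$-tuples in general position in $\CP^2$, modulo $PGL_3(\CC)$. It carries a universal family of del Pezzo surfaces with anticanonical K\"ahler forms.

\begin{theorem}\label{thm:families}
Let $n=6$ or $7$. Every smooth bundle over a compact manifold $S$ with fiber $X_n$ and structure group $\Symp_h(X_n)$ is isomorphic to the pull-back of the universal family by a map $S\to\MM_n$.
\end{theorem}

Our first reduction resembles the method that Hind, Pinsonnault and Wu \cite{HPW} used for symplectizations of lens spaces. They control a neighborhood of a sphere through the gauge group of its normal bundle, and move the problem to a Hirzebruch surface, where the ruling and a compact group of isometries govern the answer. In Section~\ref{sec:families} we take similar steps with the singular fibers of a conic bundle on $X_n$. The outcome is a family of semilinear Cauchy--Riemann equations on the Hirzebruch surface $\F_1$.

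For $n=6$ we can simply switch off the nonlinear term. For $n=7$ this may create $(-2)$-spheres, and so destroy monotonicity. In Section~\ref{sec:flow} we prevent that by moving the blown-up points along a conic while twisting by fiberwise automorphisms that fix the conic. The main estimate says that the necessary speed is bounded in a complete metric on the configuration space.

The last section also treats embedding spaces. Normalize $\CP^2$ so that a line has area $1$, and let $\mathcal E_n$ be the space of ordered $n$-tuples of disjoint unparametrized symplectic balls of capacity $1/3$.

\begin{theorem}\label{thm:balls}
For $n=6,7$ the orbit map $PU(3)\to\mathcal E_n$ is an isomorphism on $\pi_k$ for all $k\ge2$. Hence the universal cover of $\mathcal E_n$ is weakly equivalent to $SU(3)$.
\end{theorem}

The homotopy type of such spaces is known for at most four balls \cite{AKP1}, and for balls whose capacities sum to less than $1$ \cite{AKP2}. We do not treat $X_8$, where $c_1$ is no longer a sum of two or more exceptional classes, nor non-monotone forms.

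\medskip
\noindent{\bf Borrowed ideas.} The comparison of symplectic with almost complex families by inflation goes back to Kronheimer \cite{Kr} and McDuff \cite{M3}. Fibered almost complex structures and their semilinear equations were used by Siebert and Tian \cite{ST}, and Lemma~\ref{lem:node} is a family version of a normalization of Sikorav \cite{Si}. Describing $\MM_7$ through an anticanonical pair of exceptional curves is due to Looijenga \cite{Lo}. The asphericity of $\MM_6$ and $\MM_7$ is quoted from Allcock \cite{Al} and Harris \cite{Ha}.

\section{Monotone Families of $X_n$}\label{sec:families}

From now on $n\in\{6,7\}$. Write $H,E_0,\dots,E_{n-1}$ for the standard basis of $H_2(X_n)$, identify homology with cohomology, and put
\[
F=H-E_0,\qquad B=2H-E_1-\dots-E_5 .
\]
A bundle as in Theorem~\ref{thm:families} is called a \emph{monotone family}. By Moser's argument, a homologically marked bundle over $S\times[0,1]$ with fiberwise symplectic forms in the class $c_1$ has isomorphic ends.

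\subsection{Reducing symplectic families to almost complex families}

Call an almost complex structure $J$ on $X_n$ \emph{positive} if it is tamed by a form deformation equivalent to $\om$, and $c_1>0$ on every non-constant $J$-sphere. Every $\om$-tame $J$ is positive. A \emph{ruling class} is a class in the Weyl group orbit of $F$. For positive $J$ we use two standard consequences of Gromov compactness, positivity of intersections and automatic transversality \cite{M1,MS}.
\begin{enumerate}
\item[(a)] Each exceptional class is represented by exactly one $J$-sphere, which is embedded and depends smoothly on $J$. Every $J$-sphere with $c_1=1$ is exceptional: its square is odd, at least $-1$ by adjunction, and less than $1$ by the Hodge index theorem.
\item[(b)] Let $R$ be a ruling class. Remove the finitely many pairs of exceptional spheres whose classes add up to $R$. What remains is smoothly foliated by embedded $J$-spheres in the class $R$.
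\end{enumerate}

\begin{lemma}\label{lem:inflation}
A positive $J$ is tamed by a symplectic form in the class $c_1$.
\end{lemma}

\begin{proof}
For a ruling class $R$, pull back a non-negative bump form of integral $1$ from the leaf space in (b). This gives a closed form $\theta_R$ in the class $R$ with $\theta_R(v,Jv)\ge0$. The ruling classes span $H^2$. Their sum is invariant under the Weyl group, so it is a positive multiple of $c_1$. Hence $c_1$ is interior to the cone they generate. If $\om'$ tames $J$ and $N$ is large, then $Nc_1-[\om']=\sum a_RR$ with $a_R\ge0$, and $\frac1N(\om'+\sum a_R\theta_R)$ is the required form.
\end{proof}

Taming is an open condition, and it is convex in the form. So a partition of unity gives the following.

\begin{prop}\label{prop:concordance}
Suppose a marked bundle over $S\times[0,1]$ carries a smooth family of positive structures, tamed over the two ends by monotone families. Then these two monotone families are isomorphic.
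\end{prop}

\subsection{Reducing $X_n$ to a Hirzebruch surface}

Let $\pi:\F_1\to\CP^1$ be the ruling. We use coordinates $(z,w)$ in which $\pi=z$ and the exceptional section is $E_0=\{w=\infty\}$. The second chart is $(1/z,w/z)$. Let
\[
C=\{w^2=z\},
\]
parametrized by $y\mapsto(y^2,y)$. We identify a point $x\in C$ with its coordinate $y$, so that $-x$ is the other point of $C$ in its fiber. The maps $(z,w)\mapsto(\lambda^2z,\lambda w)$ with $|\lambda|=1$, together with the exchange of the two charts, generate a group $\Gamma\cong O(2)$ of isometries preserving $C$.

The holomorphic vector fields on the fibers that vanish on $C$ form a line bundle $\LL\cong\mathcal O(-1)$ over $\CP^1$, with local frame
\[
V=(w^2-z)\,\partial_w .
\]
A smooth section $v$ of $\LL$ gives a fiberwise automorphism $\exp(vV)$ of $\F_1$. For a section $\gamma$ of $\pi^*(\Lambda^{0,1}\otimes\LL)$, let $J_\gamma$ be the almost complex structure with
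\[
T^{0,1}=\langle\,\partial_{\bar w},\ \partial_{\bar z}+\gamma V\,\rangle .
\]
Its holomorphic sections are the solutions of $\partial_{\bar z}w=\gamma\cdot(w^2-z)$. If $\gamma=h$ is pulled back from $\CP^1$, then $h=\db g$ for a unique section $g$ of $\LL$, and $\exp(gV)$ carries the standard structure to $J_h$.

\begin{prop}\label{prop:normal}
Given a monotone family over $S$, there is a bundle over $S$ with fiber $\F_1$ and structure group $\Gamma$, carrying smooth families of
\begin{itemize}
\item points $x_1,\dots,x_5\in C$ and, if $n=7$, a point $q\notin C$, all on distinct fibers of $\pi$;
\item forms $h_0\in\Omega^{0,1}(\CP^1,\LL)$;
\item sections $\beta$ of $\pi^*(\Lambda^{0,1}\otimes\LL)$ vanishing near $C$ and near the fibers through the marked points.
\end{itemize}
The given family is the blow-up of $(\F_1,J_{h_0+\beta})$ at the marked points, with $E_i$ lying over $x_i$ and $E_6$ over $q$. The blown-up almost complex structures are tamed by the monotone forms.
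\end{prop}

\begin{proof}
All constructions are made smoothly over $S$. Choose a compatible $J$. For $1\le i\le n-1$ let $Z_i$ be the union of the spheres in the classes $E_i$ and $F-E_i$. The $Z_i$ are disjoint, and they are all the reducible curves in the class $F$. By Lemma~\ref{lem:node} we may perturb $J$, keeping it tame, so that each $Z_i$ has a neighborhood biholomorphic to a neighborhood of the singular fiber in a one-point blow-up of $\CP^1\times\CC$. By (b), the curves in the class $F$ are then the fibers of a smooth map $\pi:X_n\to\Sigma$ to a $2$-sphere, and $\pi$ is holomorphic near the $Z_i$.

Extend the complex structure given near the critical values to all of $\Sigma$, with the orientation induced by $J$. At a regular point of $\pi$, consider the complex structures that agree with $J$ on the fiber and make $d\pi$ complex linear. They form an affine space, in which the tame ones are convex. The one that preserves the $\om$-orthogonal complement of the fiber is tame. So we can change $J$ away from the $Z_i$, keeping it tame, so that $\pi$ is holomorphic everywhere.

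For this $J$, the classes $E_0$ and $B$ are represented by disjoint embedded spheres. The first is a section. The second maps holomorphically to $\Sigma$ with degree $2$, so it has two ramification points. Blow down $E_1,\dots,E_{n-1}$. We obtain a smooth $PGL_2(\CC)$-bundle $Y\to\Sigma$ in which $B$ is still embedded. It passes through the images of $E_1,\dots,E_5$, and misses that of $E_6$.

Choose a holomorphic coordinate $y$ on $B$ with ramification points $0,\infty$, and use $z=y^2$ on $\Sigma$. The choice is unique up to $\CC^*\rtimes\ZZ_2$, and we reduce this structure group to $\Gamma$. Let $Y\to\F_1$ be the fiberwise projective map that sends $E_0$ to $E_0$, and each point of $B$ to the point of $C$ with the same coordinate. After the small perturbation of Lemma~\ref{lem:tangency}, which is made away from the $Z_i$ and preserves tameness, this map extends over the two branch fibers as a diffeomorphism.

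On $\F_1$ we now have $T^{0,1}=\langle\partial_{\bar w},\partial_{\bar z}+b\,\partial_w\rangle$, where $b=0$ on $C$ because $C$ is holomorphic. Near the marked fibers $J$ is integrable, so $b$ is fiberwise holomorphic there. Hence $b\,\partial_w=h_0V$ near these fibers, for some form $h_0$ that we extend over $\CP^1$. The difference $b\,\partial_w-h_0V$ vanishes on $C$ and near the marked fibers. Cut it off in a thin neighborhood of $C$. This changes $J$ by a $C^0$-small amount away from the $Z_i$, so $J$ stays tame. The difference now has the form $\beta V$.
\end{proof}

\subsection{The sixteen sections}

Fix $\beta$ and $q$ as in Proposition~\ref{prop:normal}. Our parameters are $s\in S$, $t\in[0,1]$, a form $h\in\Omega^{0,1}(\CP^1,\LL)$, and points $x=(x_1,\dots,x_5)$ of $C$ such that all marked points lie on distinct fibers. We suppress $s$ from the notation. The structure $J_{h+t\beta}$ equals $J_h$ near $C$ and near $q$. So the blow-ups $X(t,h,x)$ at the marked points form a smooth family.

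These blow-ups are tamed. Indeed, $J_{h+t\beta}$ is tamed by a K\"ahler form plus a large multiple of an area form pulled back by $\pi$, and one then makes small blow-ups. The parameter space for fixed $s$ is connected, so the taming forms are deformation equivalent to $\om$.

Let $I\subset\{1,\dots,5\}$ be one of the sixteen subsets of even cardinality. Write
\[
P_I(y)=\prod_{i\in I}(y-x_i)=P_0(z)+yP_1(z),
\]
read as a binary form if some $x_i=\infty$. Since $x_i\ne\pm x_j$ for $i\neq j$, the forms $P_0$ and $P_1$ have no common zero. So $P_0+wP_1=0$ defines a holomorphic section $\sigma^0_I$ of $\F_1$, which meets $C$ exactly at the $x_i$ with $i\in I$. Over the double cover $z=y^2$ we use the fiber coordinate
\begin{equation}\label{eq:xi}
\xi=\frac{w-y}{w+y},\qquad\text{for which}\qquad V\log\xi=2y,\qquad \xi(\sigma^0_I)=\frac{P_I(y)}{P_I(-y)} .
\end{equation}

We will often use the similarity principle in the following form. If a section $u$ of a holomorphic line bundle over the sphere satisfies $|\db u|\le K|u|$, then $u=e^gu_0$, with $u_0$ holomorphic and $\|g\|_{C^{1/2}}$ bounded in terms of $K$. To see this, solve $\db g=\db u/u$.

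\begin{lemma}\label{lem:sections}
There is a unique section $v_I$ of $\LL$ such that $\sigma_I=\exp(v_IV)\,\sigma_I^0$ is $J_{h+t\beta}$-holomorphic. It depends smoothly on the parameters.
\end{lemma}

\begin{proof}
The equation is
\begin{equation}\label{eq:section}
\db v_I=h+t\beta_I,\qquad\text{where }\beta_I=\beta\circ\sigma_I .
\end{equation}
As $\deg\LL=-1$, the operator $\db:W^{1,4}\to L^4$ is an isomorphism. The right side is bounded independently of $v_I$, so Schauder's fixed point theorem gives a solution, which is smooth by elliptic regularity. The derivatives of $\beta$ along $V$ and $\bar V$ are bounded. Hence the difference $u$ of two solutions satisfies $|\db u|\le K|u|$, and vanishes by the similarity principle. For the same reason the linearized operator, which has index $0$, is invertible. The implicit function theorem gives smooth dependence.
\end{proof}

In the blow-up at $x_1,\dots,x_5$, the proper transform of $\sigma_I$ has class
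\begin{equation}\label{eq:classes}
e_I=E_0+\tfrac{|I|}2F-\sum_{i\in I}E_i,\qquad\text{and}\qquad e_I\cdot e_{I'}=\tfrac12|I\triangle I'|-1 .
\end{equation}
The classes $e_I$, together with $B$ and with $E_i$, $F-E_i$ for $1\le i\le5$, are the $27$ exceptional classes of $X_6$.

\begin{lemma}\label{lem:positive}
If $n=6$, then $X(t,h,x)$ is positive. If $n=7$, it is positive if and only if $q$ lies on none of the $\sigma_I$.
\end{lemma}

\begin{proof}
If $q\in\sigma_I$, then $e_I-E_6$ is represented by a sphere with $c_1=0$. In all other cases the $27$ classes above are represented by embedded spheres. Suppose that $A$ is the class of a simple sphere with $c_1(A)\le0$. Then $A\neq0$ by tameness, and $A$ pairs non-negatively with the $27$ classes.

For $n=6$ these classes span $H_2$ and add up to $9c_1$. This forces $A=0$, a contradiction.

For $n=7$ the classes $E_6$ and $F-E_6$ are also represented by embedded spheres, and $c_1=B+(F-E_6)$. So $c_1(A)=0$. Adjunction and the Hodge index theorem then give $A^2=-2$. Write $A=A'-mE_6$ with $A'\in H_2(X_6)$ and $m\ge0$. Then $c_1(A')=m$ and $A'^2=m^2-2$. The index theorem on $X_6$ gives $3(m^2-2)\le m^2$, so $m\le1$ and $A'^2<0$. But the $27$ lines generate the effective cone of a cubic surface, so $A'$ is nef. This is a contradiction.
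\end{proof}

\begin{lemma}\label{lem:reduction}
Suppose that the initial parameters $(1,h_0,x)$ can be deformed, smoothly over $S$ and through positive structures, to parameters with $t=0$. Then the family is pulled back from $\MM_n$.
\end{lemma}

\begin{proof}
At $t=0$ write $h=\db g$ and apply $\exp(-gV)$. The family becomes the blow-up of a bundle of projective planes along $n$ sections, the first of which corresponds to $E_0$. By positivity these are in general position. The first four trivialize the bundle of planes, so the family is induced by a smooth map $S\to\MM_n$. Now apply Proposition~\ref{prop:concordance}.
\end{proof}

For $n=6$ we keep $h_0$ and $x$ fixed and let $t$ decrease to $0$. This proves Theorem~\ref{thm:families} in that case.

\section{Deformation to the Integrable Locus for $X_7$}\label{sec:flow}

Let $n=7$. The \emph{wall} $W_I$ is the closed set of parameters for which $q\in\sigma_I$. The initial parameters lie on no wall, and we must reach $t=0$ without meeting one.

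\begin{lemma}\label{lem:two}
At most two walls pass through any point. If $W_I$ meets $W_{I'}$ and $I\neq I'$, then $|I\triangle I'|=4$.
\end{lemma}

\begin{proof}
If $|I\triangle I'|=2$, the proper transforms of $\sigma_I$ and $\sigma_{I'}$ in $X_6$ are disjoint by \eqref{eq:classes}, so they cannot both contain $q$. If $I\triangle I'$ and $I\triangle I''$ are distinct $4$-element subsets of a $5$-element set, then $|I'\triangle I''|=2$.
\end{proof}

In this section $c$ and $C$, with or without subscripts, also denote positive constants. They depend on the family $\beta$, but \emph{not on $s,t,h,x$}. We write $\chi$ for the chordal distance on a Riemann sphere.

\subsection{A complete metric and an Abel formula}

Put $z_0=\pi(q)$ and $z_i=x_i^2$. Using $\Gamma$ we may assume $|z_0|\le1$. The points $x_i$ lie in the curve $G$ obtained by removing the fiber over $z_0$ from the conic. On $G$ we have the form
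\[
\eta=\frac{dy}{y^2-z_0}.
\]
The metric $|\eta|$ does not depend on the remaining choice of frame. It makes $G$ a complete flat cylinder if $z_0\neq0$, and a plane if $z_0=0$. Let $d$ be its distance function; then $\chi\le Cd$. The involution $y\mapsto-y$ is a point reflection of $G$, with at most two fixed points.

For a velocity $\dot x$ put $u_i=\eta(\dot x_i)$, and define
\[
\|\dot x\|=\max\Big\{|u_i|,\ \frac{|u_i\mp u_j|}{d(x_i,\pm x_j)}\ (i\ne j)\Big\},\qquad
\delta(x)=\min_{i\ne j,\ \pm}d(x_i,\pm x_j).
\]
Along a path of length $\ell$ in this norm, each $x_i$ moves by at most $\ell$ and $\delta$ shrinks by at most a factor $e^{\ell}$. So the norm is complete on the space of allowed configurations.

Near a point of $W_I$ define a complex valued function $f_I$ by
\[
\sigma_I(z_0)=\exp(f_IV)\,q ,
\]
so that $W_I=\{f_I=0\}$ there. For a function $\psi$ and a form $k\in\Omega^{0,1}(\CP^1,\LL)$, written in the chart $z$, put
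\[
\langle\psi,k\rangle=\Rea\frac1\pi\int_\CC\frac{\psi\,k}{z_0-z}\,dA,\qquad
\|\psi\|_1=\sup_{\|k\|_\infty\le1}\langle\psi,k\rangle .
\]
Thus $\|\psi\|_1$ is an $L^1$-norm on the sphere with weight comparable to $1/\chi(z,z_0)$.

\begin{lemma}\label{lem:abel}
At each point of $W_I$ there is a real vector space $\KK_I$ of functions on $\CP^1$ with the following properties.
\begin{enumerate}
\item Evaluation at $z_0$ is an isomorphism $\KK_I\to\CC$.
\item For $\phi\in\KK_I$ we have $\min|\phi|\ge c_0\max|\phi|$ and $\|\phi\|_{C^{1/2}}\le C_0\max|\phi|$.
\item For $\phi\in\KK_I$ and any variation $(\dot t,\dot h,\dot x)$,
\begin{equation}\label{eq:abel}
\Rea\big(\phi(z_0)\dot f_I\big)=\Rea\sum_{i\in I}\phi(z_i)u_i+\langle\phi,\dot h+\dot t\,\beta_I\rangle .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:xi}, the variation of $\sigma_I$ is $\nu V$, where
\[
\nu=\dot v_I+\sum_{i\in I}\frac{\dot x_i}{z_i-z}.
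\]
In particular $\dot f_I=\nu(z_0)$. Differentiating \eqref{eq:section} gives, away from the poles,
\[
\partial_{\bar z}\nu=\dot h+\dot t\,\beta_I+a\nu+a'\bar\nu .
\]
Here $a$ and $a'$ are $t$ times the derivatives of $\beta$ along $V$ and $\bar V$, evaluated on $\sigma_I$. As tensors on the sphere they are bounded by a constant that depends only on $\beta$. They vanish near $z_0$ and near the $z_i$ with $i\in I$.

Let $\KK_I$ be the space of solutions on $\CP^1$ of
\[
\partial_{\bar z}\phi+a\phi+\frac{z_0-z}{\bar z_0-\bar z}\,\bar a'\bar\phi=0 .
\]
By the similarity principle each solution is a constant times $e^g$, with $g$ uniformly bounded in $C^{1/2}$. This gives (2), and shows that evaluation at $z_0$ is injective. The operator has real index $2$, so (1) follows.

Since $\phi\nu$ is a section of $\mathcal O(-1)$ with simple poles, the Cauchy--Pompeiu formula reads
\[
\phi(z_0)\nu(z_0)=\sum_{i\in I}\frac{\phi(z_i)\dot x_i}{z_i-z_0}+\frac1\pi\int_\CC\frac{\partial_{\bar z}(\phi\nu)}{z_0-z}\,dA .
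\]
The terms of the integrand that involve $a$ cancel. Those that involve $a'$ are
\[
\frac{a'\phi\bar\nu}{z_0-z}-\frac{\bar a'\bar\phi\nu}{\bar z_0-\bar z},
\]
which is purely imaginary. Taking real parts gives \eqref{eq:abel}. The case $x_i=\infty$ follows by continuity.
\end{proof}

\subsection{Two sections through $q$}

Consider a point of $W_I\cap W_{I'}$. Give the ten labelled points $\pm x_i\in G$ the weights
\[
m(x_i)=1_I(i)-1_{I'}(i),\qquad m(-x_i)=-m(x_i).
\]
Four of them have weight $1$ and four have weight $-1$. A \emph{$\rho$-cluster} is a class of the equivalence relation on these points generated by $d<\rho$. Its weight is the sum of the weights of its points. Let $r_0\le1$ be a small constant, to be fixed in Proposition~\ref{prop:speed}, and put
\[
r=\sup\{\rho\le r_0:\text{ some $\rho$-cluster has non-zero weight}\}.
\]
We claim that
\begin{equation}\label{eq:rlower}
r\ge\min(r_0,\delta(x)).
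\end{equation}
For $\rho\le\delta(x)$, each cluster is a single point or a pair $\{x_i,-x_i\}$. In the second case $x_i$ is within $\rho/2$ of a fixed point of the involution. This can happen for at most one index per fixed point. Since $|I\triangle I'|=4$, some single point has non-zero weight, and \eqref{eq:rlower} follows. The supremum defining $r$ is attained, because the clusters for $\rho$ slightly less than $r$ are the $r$-clusters.

The next lemma says that the nonlinear term can only distinguish $\sigma_I$ from $\sigma_{I'}$ to order $r$.

\begin{lemma}\label{lem:close}
For every continuous function $\phi$ we have $|\langle\phi,\beta_I-\beta_{I'}\rangle|\le Cr\max|\phi|$.
\end{lemma}

\begin{proof}
This is clear if $r=r_0$, so let $r<r_0$. For $\rho$ slightly greater than $r$, all $\rho$-clusters have weight zero. So we can list the points of weight $1$ as $a_1,\dots,a_4$ and those of weight $-1$ as $a'_1,\dots,a'_4$, in such a way that $a'_k$ is joined to $a_k$ by a path $\gamma_k\subset G$ of length at most $9r$.

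We work on the $y$-sphere with its round metric. Let $y_0^2=z_0$, and for $y$ off the paths put
\[
\lambda(y)=\sum_{k=1}^4\int_{\gamma_k}\Big(\frac1{a-y}-\frac1{a-y_0}\Big)da .
\]
The integrand has modulus
\[
\frac{\chi(y,y_0)}{\chi(a,y)\chi(a,y_0)}\cdot\frac{|da|}{1+|a|^2}\ \le\ C\,\frac{\chi(y,y_0)}{\chi(a,y)}\,|\eta(a)| .
\]
Since $1/\chi(a,\cdot)$ is integrable, uniformly in $a$, we obtain
\begin{equation}\label{eq:lambda}
\int\frac{|\lambda(y)|}{\chi(y,y_0)}\,dA\le Cr .
\end{equation}

By \eqref{eq:xi}, the rational function $\xi(\sigma_I^0)/\xi(\sigma^0_{I'})$ has divisor $\sum([a_k]-[a'_k])$. So it is a constant multiple of $e^\lambda$, and $\lambda(y_0)=0$. The ratio $\xi(\sigma_I)/\xi(\sigma_{I'})$ equals $1$ at $y_0$, because both sections pass through $q$. Therefore
\[
\xi(\sigma_I)/\xi(\sigma_{I'})=e^{\lambda+\mu},
\]
where $\mu$ is the smooth function $2y(v_I-v_{I'})$ minus its value at $y_0$.

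Let $\Delta$ be the $(0,1)$-form $2y(\beta_I-\beta_{I'})\,d\bar z$ on the $y$-sphere. In \eqref{eq:section} the form $h$ cancels, so $\db\mu=t\Delta$. Moreover $\sigma_I$ is obtained from $\sigma_{I'}$ by the flow of $V$ for the complex time $(\lambda+\mu)/2y$. The derivatives of $\beta$ along this flow are bounded. Checking in the two charts, we get
\begin{equation}\label{eq:Delta}
|\Delta|\le C|\lambda+\mu|\quad\text{almost everywhere.}
\end{equation}
Thus $\db\mu=A(\lambda+\mu)$ for a uniformly bounded form $A$. Write $A=\db g$ with $g$ uniformly bounded. Then $\db(e^{-g}\mu)=e^{-g}A\lambda$ and $\mu(y_0)=0$. Cauchy's formula gives
\[
|\mu(y)|\le C\int\frac{|\lambda(\zeta)|}{\chi(\zeta,y)\,\chi(\zeta,y_0)}\,dA(\zeta).
\]
Integrating in $y$ and using \eqref{eq:lambda}, we find $\|\mu\|_{L^1}\le Cr$. By \eqref{eq:Delta} and \eqref{eq:lambda}, $\|\Delta\|_{L^1}\le Cr$ as well.

Finally, $dz/(z-z_0)=2y\,\eta$. So $\langle\phi,\beta_I-\beta_{I'}\rangle$ is bounded by a constant times $\int|\phi||\eta||\Delta|$ over the $y$-sphere. As $\beta$ vanishes near the fiber over $z_0$, the form $\eta$ is uniformly bounded on the support of $\Delta$. The lemma follows.
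\end{proof}

\subsection{Moving along the walls}

\begin{prop}\label{prop:speed}
There is a constant $C_1$ with the following property. For each $\delta_1>0$ there is a finite-dimensional $\Gamma$-invariant space $\HH\subset\Omega^{0,1}(\CP^1,\LL)$ such that, at every point with $\delta(x)\ge\delta_1$:
\begin{enumerate}
\item the differentials of the functions $f_I$, for the walls through the point, are jointly surjective on variations $(\dot h,\dot x)$ with $\dot h\in\HH$;
\item there is a variation with $\dot t=-1$, $\dot h\in\HH$ and $\|\dot h\|_\infty,\|\dot x\|\le C_1$, for which all these $\dot f_I$ vanish.
\end{enumerate}
\end{prop}

It is essential that $C_1$ does not depend on $\delta_1$.

\begin{proof}
\emph{Choice of $\HH$.} Let $\epsilon>0$. The functions $\psi$ with $\|\psi\|_{C^{1/2}}\le2C_0$ form a compact subset of $C^0$, and $z_0$ ranges over a compact set. Smooth forms can be uniformly approximated by forms lying in finite-dimensional $\Gamma$-invariant subspaces. So there is an $\HH$ such that, for all these $\psi$ and $z_0$,
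\begin{equation}\label{eq:H}
\sup\{\langle\psi,k\rangle:k\in\HH,\ \|k\|_\infty\le1\}\ge\|\psi\|_1-\epsilon .
\end{equation}
We fix $\epsilon$ below.

\emph{The dual statement.} Suppose two walls $W_I,W_{I'}$ pass through the point. By Lemma~\ref{lem:abel}, each real linear functional $\Phi$ of $(\dot f_I,\dot f_{I'})$ is given by a pair $\phi\in\KK_I$, $\phi'\in\KK_{I'}$. If there is only one wall, take $\phi'=0$ in what follows. Scale a non-zero $\Phi$ so that the larger of $\max|\phi|$ and $\max|\phi'|$ is $1$, and put $\psi=\phi+\phi'$. By \eqref{eq:abel},
\[
\Phi=\Rea\Big(\sum_{i\in I}\phi(z_i)u_i+\sum_{i\in I'}\phi'(z_i)u_i\Big)+\langle\psi,\dot h\rangle+\dot t\,T,
\qquad T=\langle\phi,\beta_I\rangle+\langle\phi',\beta_{I'}\rangle .
\]
Let $N$ be the supremum of $\Phi$ over variations with $\dot t=0$, $\dot h\in\HH$ and $\|\dot h\|_\infty,\|\dot x\|\le1$. By the separation theorem for convex sets, both claims follow once we show that
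\begin{equation}\label{eq:dual}
N>0\qquad\text{and}\qquad|T|\le C_1N .
\end{equation}
By \eqref{eq:H} we always have $N\ge\|\psi\|_1-\epsilon$. Let $\epsilon_0\le\frac12$ be a small constant.

\emph{Case 1: $\max|\psi|>\epsilon_0$.} This includes the case of a single wall. The H\"older bound gives $\|\psi\|_1\ge c_1$, with $c_1$ depending only on $\epsilon_0$ and $C_0$. If $\epsilon\le c_1/2$, then $N\ge c_1/2$. Since $|T|\le C$, we obtain \eqref{eq:dual}.

\emph{Case 2: $\max|\psi|\le\epsilon_0$.} Now $\max|\phi|\ge\frac12$, so $\min|\phi|\ge c_0/2$. Let $Q$ be an $r$-cluster of non-zero weight $m(Q)$. The cluster $-Q$ has the opposite weight, so it is disjoint from $Q$. For $|\theta|=1$ put
\[
u_i=r\theta\ \text{ if }x_i\in Q,\qquad u_i=-r\theta\ \text{ if }-x_i\in Q,\qquad u_i=0\ \text{ otherwise.}
\]
Distinct clusters are at distance at least $r$, so $\|\dot x\|\le2$. On this variation, with $\dot t=0$ and $\dot h=0$,
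\[
\Phi=\Rea\Big(r\theta\sum_{a\in Q}m(a)\,\phi(a^2)+\sum_{i\in I'}\psi(z_i)u_i\Big).
\]
The cluster has diameter at most $9r_0$, and $|m(Q)|\ge1$. So for a suitable $\theta$,
\[
\Phi\ge r\big(c_0/2-Cr_0^{1/2}-4\epsilon_0\big),
\]
where this $C$ is a universal multiple of $C_0$. Fix $r_0$ and $\epsilon_0$ so that the bracket is at least $c_0/4$. Then $N\ge c_0r/8>0$.

Now fix $\epsilon=\min(c_1/2,r_0,\delta_1)$. By \eqref{eq:rlower} we have $\epsilon\le r$, so $\|\psi\|_1\le N+r$. By Lemma~\ref{lem:close},
\[
|T|=\big|\langle\psi,\beta_{I'}\rangle+\langle\phi,\beta_I-\beta_{I'}\rangle\big|\le C(\|\psi\|_1+r)\le C(N+2r)\le C\Big(1+\frac{16}{c_0}\Big)N .
\]
This proves \eqref{eq:dual}, with a constant independent of $\delta_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:families} for $n=7$]
Let $\delta_0$ be the minimum over $S$ of $\delta(x)$ for the initial configurations. Put $\delta_1=e^{-C_1-2}\delta_0$, and take $\HH$ from Proposition~\ref{prop:speed}. Let $\mathcal P$ be the finite-dimensional manifold of parameters $(s,t,h,x)$ with $h-h_0\in\HH$ and $\delta(x)>\delta_1$. It is well defined because $\HH$ is $\Gamma$-invariant. By part (1) of the proposition, the walls are closed submanifolds of $\mathcal P$.

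Each point of $\mathcal P$ has a neighborhood that meets only the walls through that point, and that carries a smooth vector field with
\[
\dot s=0,\qquad\dot t=-1,\qquad\|\dot h\|_\infty,\ \|\dot x\|<C_1+1,\qquad\dot f_I=0\ \text{ for these walls.}
\]
Indeed, part (2) gives such a vector at the point, and part (1) lets us extend it. These conditions, with the last one read as tangency to the walls, are convex. So a partition of unity gives a vector field on $\mathcal P$ that satisfies the same bounds and is tangent to every wall.

Consider its flow lines starting at the initial parameters. Up to time $1$, the form $h-h_0$ stays bounded in $\HH$, each $x_i$ stays in a compact subset of $G$, and $\delta(x)\ge e^{-C_1-1}\delta_0>\delta_1$. So the flow lines exist until they reach $t=0$. They start off the walls, and the field is tangent to the walls, so they never meet one. By Lemma~\ref{lem:positive} all structures along the way are positive. Lemma~\ref{lem:reduction} completes the proof.
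\end{proof}

\section{Hamiltonian Groups and Spaces of Ball Packings}

We need the following facts about the complex moduli spaces.

\begin{theorem}[Allcock \cite{Al}, Harris \cite{Ha}]\label{thm:aspherical}
The moduli orbifolds of smooth cubic surfaces and of smooth plane quartics have contractible universal covers. In the second case this says that the complement of the hyperelliptic locus in the Teichm\"uller space of genus $3$ is aspherical.
\end{theorem}

The manifold $\MM_6$ is the moduli space of marked cubic surfaces. The manifold $\MM_7$ is the moduli space of non-hyperelliptic curves of genus $3$ with a level $2$ structure, see \cite{DO}. They are orbifold covers of the two spaces in Theorem~\ref{thm:aspherical}, so both are aspherical.

\begin{proof}[Proof of Theorem~\ref{thm:ham}]
As $X_n$ is simply connected, $\Ham(X_n)$ is the identity component of $\Symp_h(X_n)$. An element of $\pi_k\Ham(X_n)$ with $k\ge1$ defines, by clutching, a monotone family over $S^{k+1}$. By Theorem~\ref{thm:families} this family is induced by a map $S^{k+1}\to\MM_n$. The map is null-homotopic, so the family is trivial and the element is zero.
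\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balls}]
The space $\mathcal E_n$ is connected \cite{M2}, and blowing up a packing gives a monotone $X_n$. By \cite{LP}, see also \cite{AKP1}, there is a homotopy fibration
\[
\Symp(X_n;\mathbf E)\longrightarrow\Symp(\CP^2)\longrightarrow\mathcal E_n ,
\]
where $\Symp(X_n;\mathbf E)$ is the group preserving each of the $n$ exceptional spheres.

The group $\Symp_h(X_n)$ acts transitively on the space $\mathcal C$ of $n$-tuples of disjoint symplectic spheres in the classes $E_i$, with stabilizer $\Symp(X_n;\mathbf E)$. By (a), every compatible $J$ determines a point of $\mathcal C$. This map from the contractible space of compatible structures is a weak equivalence, as in \cite{LP} and \cite[Appendix A]{Ev}. So $\Symp(X_n;\mathbf E)$ is weakly equivalent to $\Symp_h(X_n)$, whose components are weakly contractible by Theorem~\ref{thm:ham}. The long exact sequence, together with Gromov's equivalence $PU(3)\simeq\Symp(\CP^2)$ \cite{Gr}, gives the result.
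\end{proof}

\appendix
\section{Two Normal Forms}

We prove the two lemmas used in Proposition~\ref{prop:normal}. All objects depend smoothly on a point $s$ of a compact manifold.

\begin{lemma}\label{lem:node}
Let $Z$ be a union of two embedded $J$-spheres of square $-1$ that meet transversally in one point. After an arbitrarily $C^0$-small change of $J$ near $Z$, which keeps the spheres holomorphic, a neighborhood of $Z$ is biholomorphic to a neighborhood of the singular fiber in a one-point blow-up of $\CP^1\times\CC$.
\end{lemma}

\begin{proof}
Let $T_1,T_2$ be the tangent lines of the spheres at the node. Choose a second point on each sphere; this is a contractible choice. The spheres are then identified holomorphically with $T_j\cup\{\infty\}$. Let $N$ be the complex surface obtained from $T_1\oplus T_2$, with coordinates $(\zeta_1,\zeta_2)$, by adding the charts $(\zeta_1^{-1},\zeta_1\zeta_2)$ and $(\zeta_1\zeta_2,\zeta_2^{-1})$. This is the required model, and it contains $Z$ as the fiber $\zeta_1\zeta_2=0$.

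Extend the identity of $Z$ to a diffeomorphism $\Psi$ from a neighborhood of the node in $N$. The structures $\Psi_*J_N$ and $J$ agree at the node and on the tangent planes of $Z$. Two nearby complex structures can be interpolated by applying $A\mapsto A(-A^2)^{-1/2}$ to their convex combinations, and this does not change them on a plane where they agree. So, after a small change of $J$, the map $\Psi$ is holomorphic near the node.

Next extend $\Psi$ to a neighborhood of $Z$, with complex linear derivative along $Z$. On each sphere this requires an isomorphism of complex normal bundles that is prescribed near the node. Both bundles have degree $-1$. So these isomorphisms form a torsor under the group of maps $S^2\to\CC^*$ equal to $1$ near a point, which is weakly contractible. The remaining choices, of complex complements and tubular neighborhoods, are also contractible. Hence the extension exists in families. Now $\Psi_*J_N=J$ along $Z$, and a second interpolation finishes the proof.
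\end{proof}

\begin{lemma}\label{lem:tangency}
Let $Y\to\Sigma$, $E_0$ and $B$ be as in the proof of Proposition~\ref{prop:normal}. After an arbitrarily $C^0$-small change of $J$ and a $C^1$-small change of $B$, both away from $E_0$ and the marked fibers, the following holds. The projection and $B$ are still holomorphic, and the map $Y\to\F_1$ defined there extends to a diffeomorphism.
\end{lemma}

\begin{proof}
We treat the ramification point $y=0$. Over a small disc around $z=0$, choose a smooth function $w$ on $Y\setminus E_0$ that is an affine coordinate on each fiber. Such coordinates can be chosen over all of $S$, up to constant factors, by a partition of unity. When the branch point is close to a marked fiber, $J$ is integrable over the disc and we take $w$ to be holomorphic.

Holomorphic sections satisfy an equation $\partial_{\bar z}w=b(z,w)$. So $B$ is given by $w=f(y)$, where
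\[
\partial_{\bar y}f=2\bar y\,b(y^2,f).
\]
Subtracting a constant and a multiple of $\bar z$ from $w$, we arrange that $f(0)=0$ and $b(0,0)=0$. Then $\partial_{\bar y}f=O(|y|^2)$, so
\[
f=a_1y+a_2y^2+O(|y|^3),
\]
and $a_1\ne0$ because $B$ is embedded. Let $\kappa$ be a cut-off function equal to $1$ near $0$ and supported in $[0,1]$. Let $\vartheta:S\to[0,1]$ vanish when the branch point is very close to a marked fiber, and equal $1$ except where $w$ was chosen holomorphic. Put
\[
f_\epsilon=f-\vartheta(s)\,\kappa(|y|/\epsilon)\,(f-a_1y-a_2y^2).
\]
Then $f_\epsilon$ is $C^1$-close to $f$, and it is holomorphic near $y=0$ for every $s$. On $|y|\le\epsilon$, both $\partial_{\bar y}f_\epsilon/2\bar y$ and $b(y^2,f_\epsilon)$ are smooth and of size $O(\epsilon)$. They agree where $f_\epsilon$ coincides with $f$ on an open set. Extend their difference from the new embedded curve to a tubular neighborhood, and add it to $b$. This changes $J$ by $O(\epsilon)$ and makes the new curve holomorphic. For small $\epsilon$ the changes avoid the marked fibers.

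Near $y=0$ we can now write $f_\epsilon=f_0(z)+yf_1(z)$, with $f_0,f_1$ holomorphic and $f_1(0)\ne0$. The map to $\F_1$ is $w\mapsto(w-f_0)/f_1$, which is a diffeomorphism across $z=0$.
\end{proof}

\end{document}
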